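\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}
\title[Prevention of singularities in parabolic systems]{Young Correctors and the Prevention of Singularities by Noise in Parabolic Systems}
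\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak solutions of linear parabolic systems with bounded measurable coefficients can become unbounded in finite time. We prove that Brownian transport noise of large intensity $\sigma$ prevents this. Almost surely, all weak solutions are H\"older continuous with exponent $1-\sigma_0/\sigma$, where $\sigma_0$ depends only on the dimensions and the ellipticity constant. This answers a question of Beck and Flandoli. Fractional noise with Hurst index $H<\frac12$, of any intensity, makes even the gradient H\"older continuous. Singularities can survive a weak Brownian noise and every noise of H\"older regularity above $\frac12$. The regularity results rest on a deterministic theory for systems whose coefficients are regular in space only after integration in time.
\end{abstract}

\maketitle

\section{Introduction}
By the theorem of De Giorgi and Nash, weak solutions of a real scalar equation $\partial_tu=\dv(A\nabla u)$ are H\"older continuous as soon as $A$ is bounded, measurable and uniformly elliptic. For systems this is false. De Giorgi \cite{DG} found unbounded stationary solutions in dimension $d\ge3$. Star\'a and John \cite{SJ} constructed solutions that blow up in finite time from regular data when $d\ge3$, and Mooney \cite{Moo} did so when $d=2$. For measurable coefficients, H\"older continuity is known under structural conditions, for instance when the system is close enough to the heat equation \cite{Kal,Kos}.

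Transport noise, on the other hand, can improve the behaviour of a partial differential equation. It restores uniqueness for transport equations with H\"older drift \cite{FGP}, and it controls the vorticity in a three-dimensional Navier--Stokes model with high probability \cite{FL}. This led Beck and Flandoli \cite{BF} to consider the system
\begin{equation}\label{eq:main}
 du=\dv\big(A(t,x)\nabla u\big)dt+\partial_ku\circ dw^k_t,\qquad u(t,x)\in\R^m,\quad x\in\R^d,
\end{equation}
with $w=\sigma W$, where $W$ is a standard $d$-dimensional Brownian motion. The mean $\E u$ solves the deterministic system with coefficient $A+\frac{\sigma^2}2I$. For large $\sigma$ this system is close to a heat equation, so the mean is not singular. Beck and Flandoli left open whether noise can prevent the singularities of $u$ itself. The additional Laplacian is of no direct use for this question, because it cancels exactly in the energy balance of $u$.

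We answer the question by showing that {\it a sufficiently strong Brownian transport noise restores the De Giorgi--Nash theorem, path by path, for every uniformly parabolic linear system with measurable coefficients.} We also show that Brownian motion is the borderline case. A rougher fractional noise works at every intensity, while a smoother noise may fail at every intensity. The precise statements follow the notation.

\subsection{Notation}
Fix $d,m\ge1$ and $K\ge1$. Repeated indices are summed. A \emph{coefficient field} is a Borel function $a(t,x)$, with values in the linear maps of $\R^{m\times d}$, such that
\begin{equation}\label{eq:ell}
 a(t,x)\xi\cdot\xi\ge K^{-1}|\xi|^2,\qquad|a(t,x)\xi|\le K|\xi|\qquad\text{for all }\xi\in\R^{m\times d}.
\end{equation}
No symmetry is assumed. We write $a=(a^{ij})_{i,j\le d}$ with $m\times m$ blocks, so that $\dv(a\nabla v)=\partial_i(a^{ij}\partial_jv)$. The $j$-th column of $\xi$ is $\xi_j$.

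For $z=(t,x)$ let $Q_r(z)=(t-r^2,t)\times B_r(x)$, and let $Q_r=Q_r(0,0)$. For a cylinder $Q$, let $(f)_Q$ be the mean of $f$ over $Q$, and put
\[
 |f|_Q:=\big((|f|^2)_Q\big)^{1/2},\qquad
 [f]_{\alpha;Q}:=\sup_{(t,x)\ne(t',x')\in Q}\frac{|f(t,x)-f(t',x')|}{(|t-t'|^{1/2}+|x-x'|)^\alpha}.
\]
We write $f\in C^{\alpha/2,\alpha}_{\rm loc}$ if $f$ has a version for which this seminorm is locally finite. The spatial H\"older seminorm on a ball $B$ is $[\,\cdot\,]_{C^\alpha(B)}$, and $P_t=e^{t\Delta}$ is the heat semigroup.

The process $W^H$ is a $d$-dimensional fractional Brownian motion with Hurst index $H$, and $W=W^{1/2}$. Constants $C$ depend only on $d,m,K$ and on the exponents in the statement at hand, unless we say otherwise.

\subsection{Main Results}
\begin{assumption}\label{ass}
Throughout the paper:
\begin{itemize}
 \item[$(H^A)$] $A$ is a deterministic coefficient field on $(0,\infty)\times\R^d$;
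 \item[$(H^w)$] $w:[0,\infty)\to\R^d$ is a continuous path.
\end{itemize}
\end{assumption}
The noise in \eqref{eq:main} disappears in the moving frame
\begin{equation}\label{eq:frame}
 v(t,x):=u(t,x-w_t),\qquad a(t,x):=A(t,x-w_t).
\end{equation}
\begin{definition}\label{def:sol}
Let $\cO\subset(0,\infty)\times\R^d$ be open. A function $u$ with $u,\nabla u\in L^2_{\rm loc}(\cO)$ is a \emph{weak solution} of \eqref{eq:main} in $\cO$ if
\begin{equation}\label{eq:v}
 \partial_tv=\dv(a\nabla v)
\end{equation}
in the sense of distributions on the open set $\{(t,x):(t,x-w_t)\in\cO\}$.
\end{definition}
For smooth $w$ this is the usual notion. For $w=\sigma W$, the It\^o form of \eqref{eq:main} is
\[
 du=\Big(\dv(A\nabla u)+\frac{\sigma^2}2\Delta u\Big)dt+\sigma\partial_ku\,dW^k_t.
\]
Almost every realization of an adapted local energy solution of this equation satisfies Definition \ref{def:sol}, by the It\^o--Wentzell formula \cite{Kry} applied after a spatial cutoff. The definition itself requires neither adaptedness nor initial or boundary conditions.

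The following theorem collects our results. Quantitative versions are Theorems \ref{thm:BM}, \ref{thm:fBm} and \ref{thm:sing} in Section \ref{sec:final}.
\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold.
\begin{enumerate}[(i)]
 \item There is $\sigma_0=\sigma_0(d,m,K)$ with the following property. If $w=\sigma W$ with $\sigma>\sigma_0$, then almost surely every weak solution of \eqref{eq:main}, on every open set, belongs to $C^{\alpha/2,\alpha}_{\rm loc}$ with $\alpha=1-\sigma_0/\sigma$.
 \item Let $w=\sigma W^H$ with $H<\frac12$ and any $\sigma>0$. Then almost surely every weak solution and its gradient are continuous, and $\nabla u$ is locally $\alpha$-H\"older in space for every $\alpha<\min\{1,\frac1{2H}-1\}$.
 \item Let $d=m\ge3$. There are $K$, a time-independent coefficient field $A$ and $\sigma_1>0$ such that \eqref{eq:main} has a weak solution that is not locally bounded in each of the following cases: almost surely if $w=\sigma W$ with $\sigma<\sigma_1$, and for every $w\in C^\beta_{\rm loc}$ with $\beta>\frac12$.
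\end{enumerate}
\end{theorem}
Parts (i) and (ii) apply to the linear systems in \cite{DG,SJ,Moo} and to scalar equations with complex coefficients. The null sets depend on $A$, but not on the solution. Part (i) extends to quasilinear systems close to a linear one (Corollary \ref{cor:quasi}).

\begin{remark}
By conditioning, $A$ may be random and independent of $w$. It cannot be an arbitrary adapted field, since the choice $A(t,x)=A_0(t,x+w_t)$ removes the effect of the noise. Similarly, this noise only translates the solutions of a nonlinear system without explicit dependence on $x$. We do not determine the smallest admissible intensity in (i), and we do not claim that the rate $1/\sigma$ is optimal.
\end{remark}

\subsection{Idea of the analysis and organization}
Our starting point is an idea of Bugini, Coghi, L\^e and Ling \cite{BCLL}. They solve Kolmogorov equations containing a transport term $g\cdot\nabla u\,d\gamma_t$, where $\gamma$ is only $\beta$-H\"older. Their key estimate \cite[Lemma 2.12]{BCLL} says that the Young integral of the heat semigroup against $d\gamma$ gains a full spatial derivative if $\beta>\frac12$. The transport term is then of lower order.

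We apply this idea to the derivative of the leading coefficient. Formally, \eqref{eq:v} reads
\begin{equation}\label{eq:formal}
 dv=a^{ij}\partial_i\partial_jv\,dt+d\big(\partial_i\cA^{ij}_{0,t}\big)\,\partial_jv,\qquad
 \cA_{s,t}(x):=\int_s^ta(\tau,x)\,d\tau.
\end{equation}
Although $\nabla a$ is only a distribution, averaging along $\sigma W^H$ makes $\nabla\cA_{s,t}$ a function of size $\sigma^{-1}|t-s|^{1-H}$ when $H\le\frac12$. So the last term in the equation is a Young transport term for $H<\frac12$. For $H=\frac12$ it is critical, but carries the small factor $\sigma^{-1}$.\\

{\it Systems with Young coefficients.} We cannot freeze the coefficient as in \cite{BCLL}, because the oscillation of $a$ is not small at any scale. Instead we use the Young integral $\chi_t=\int^tP_{t-s}\,d\nabla\cA_{0,s}$, suitably localized, as a corrector in the sense of homogenization. Let $\kappa(z,r)$ be its rescaled energy norm on $Q_r(z)$. In Section \ref{sec:det} we show that the mean square of $\nabla v$ grows at most like $\exp(C\sum_k\kappa(z,r_k))$ along a geometric sequence of radii $r_k$. For $\beta>\frac12$ the sum converges, and a Schauder estimate follows.\\

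{\it The Brownian case.} At $\beta=\frac12$ the Young bound diverges logarithmically. In Section \ref{sec:noise} we view the whole corrector as one additive functional of $W$ with values in a Hilbert space. Davie's estimate and the energy inequality for the heat equation then show that $\sigma\kappa(z,r)$ has Gaussian tails, uniformly in $\sigma$. Different scales depend mainly on disjoint increments of $W$. Hence the sum over $n$ scales is $O(n/\sigma)$, with a probability high enough to treat all points at once. Section \ref{sec:final} concludes the proofs of (i) and (ii). It also proves (iii), by following De Giorgi's singular solution up to a slow point of the noise.

\subsection{Literature discussion}
The closest work is \cite{BF}. Besides the result on $\E u$, it extends Kalita's theorem \cite{Kal} to stochastic systems. Schauder estimates for stochastic systems with H\"older coefficients are proved in \cite{DLZ}. For scalar equations with measurable coefficients and transport noise, \cite{DaGe} proves almost sure continuity at each fixed point, and \cite{ASV} proves H\"older continuity when the noise is smooth in space. These results preserve a regularity that the deterministic equation already has. We know of no earlier result in which noise gives pathwise continuity for general systems satisfying \eqref{eq:ell}.

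The smoothing of time integrals along irregular paths is due to Davie \cite{Dav} and to Catellier and Gubinelli \cite{CG}; see also \cite{GG}. Bechtold and Hofmanov\'a \cite{BH} applied it to the diffusion coefficient of an SDE to construct weak solutions. Lemmas \ref{lem:davie} and \ref{lem:avg} are variants of these known estimates. We prove the first by the time reversal argument of \cite{FPS,Sha}, and the second by the Clark--Ocone formula, in the spirit of \cite{CDR,GG}. The excess iteration goes back to Campanato \cite{Cam}, and its combination with correctors and compactness to Avellaneda and Lin \cite{AL}. The summability of $\kappa$ over scales plays the role of the Dini mean oscillation condition of \cite{DK}.

\section{Parabolic systems with Young coefficients}\label{sec:det}
\subsection{Solutions and energy estimates}
This section is deterministic, and $a$ is an arbitrary coefficient field, defined for all $x\in\R^d$ and for the times under consideration. A solution of
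\begin{equation}\label{eq:F}
 \partial_tv=\dv(a\nabla v+F)\quad\text{in }Q=(t_1,t_2)\times B,\qquad F\in L^2(Q),
\end{equation}
is a distributional solution with $v,\nabla v\in L^2(Q)$. We use four classical facts; see for instance \cite{Cam,GS,Lio}.
\begin{enumerate}[(F1)]
 \item (Caccioppoli) Let $Q'=(t_1',t_2)\times B'$ with $t_1'>t_1$ and $B'\Subset B$. Then $v\in C([t_1',t_2];L^2(B'))$ and
 \[
  \sup_{t_1'\le t\le t_2}\|v(t)\|_{L^2(B')}+\|\nabla v\|_{L^2(Q')}\le C_{Q,Q'}\big(\|v\|_{L^2(Q)}+\|F\|_{L^2(Q)}\big).
 \]
 In particular, $|\nabla v|_{Q_r}\le C(r^{-1}|v|_{Q_{2r}}+|F|_{Q_{2r}})$ if $Q=Q_{2r}$.
 \item (Poincar\'e) If $Q=Q_r(z)$, then $|v-(v)_Q|_Q\le Cr(|\nabla v|_Q+|F|_Q)$.
 \item (Aubin--Lions) Let $v_n$ solve \eqref{eq:F} with coefficient fields $a_n$ and sources $F_n$. If $v_n,\nabla v_n,F_n$ are bounded in $L^2(Q)$, then $(v_n)$ is relatively compact in $L^2(Q)$.
 \item (Campanato) Let $\alpha\in(0,1]$ and $f\in L^2(Q_1(z_0))$. If $|f-(f)_{Q_r(z)}|_{Q_r(z)}\le Lr^\alpha$ for all $z\in\overline{Q_{1/2}(z_0)}$ and $r\le\frac14$, then $[f]_{\alpha;Q_{1/2}(z_0)}\le C(d)L/\alpha$.
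\end{enumerate}
For a solution $v$ we put
\[
 D(z,r):=|\nabla v|_{Q_r(z)},\qquad\cE(z,r):=\big|\nabla v-(\nabla v)_{Q_r(z)}\big|_{Q_r(z)}=\min_\xi|\nabla v-\xi|_{Q_r(z)},
\]
and we omit $z$ when it is the origin.

\subsection{Correctors and Young integration}
Fix $\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$, and $\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$. For a distribution $f$ on $B_2$ let
\[
 \Pi f:=\eta\,(f-\langle f,\varphi\rangle),
\]
extended by zero and applied entrywise to tensors. Then
\begin{equation}\label{eq:Pi}
\begin{gathered}
 \|\Pi f\|_{L^2(\R^d)}+\|\Pi\partial_kf\|_{H^{-1}(\R^d)}\le C\|f\|_{L^2(B_2)},\\
 \|\Pi f\|_{L^2(\R^d)}\le C[f]_{C^\alpha(B_2)}.
\end{gathered}
\end{equation}
Let $\cH:=L^2((-1,0);H^1(\R^d))$, with values in the appropriate space of tensors.

\begin{definition}
For $a\in L^2((-1,0)\times B_2)$ and $k=1,\dots,d$, define
\[
 \chi_k(t):=\int_{-1}^tP_{t-s}\Pi\partial_ka(s)\,ds,\qquad c_k(t):=\langle\partial_ka(t),\varphi\rangle,\qquad\kappa(a):=\sum_{k=1}^d\|\chi_k\|_{\cH}.
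\]
We call $\chi$ the \emph{corrector} of $a$. For $z=(t,x)$ and $r>0$, put
\[
 a_{z,r}(s,y):=a(t+r^2s,x+ry),\qquad\kappa(z,r):=\kappa(a_{z,r}).
\]
\end{definition}
By \eqref{eq:Pi} and the energy estimate for the heat equation, $\kappa$ is a continuous seminorm on $L^2((-1,0)\times B_2)$. If $a$ is a coefficient field, then $|c_k|\le C$. By construction,
\begin{equation}\label{eq:decomp}
 \partial_ka=c_k(t)+(\partial_t-\Delta)\chi_k\quad\text{in }Q_1.
\end{equation}

We record two consequences. First, testing \eqref{eq:decomp} with a scalar function $\phi\in C_c^\infty(Q_1)$ gives
\begin{equation}\label{eq:dual}
 \Big|\int_{Q_1}\big(a\,\partial_k\phi+c_k\phi\big)\Big|\le\kappa(a)\big(\|\partial_t\phi\|_{L^2((-1,0);H^{-1}(\R^d))}+\|\nabla\phi\|_{L^2(Q_1)}\big).
\end{equation}
By mollification, this holds for every $\phi\in L^2$ with compact support in $Q_1$ for which the two norms on the right are finite.

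Second, affine functions can be corrected to approximate solutions. For $\xi\in\R^{m\times d}$ let
\[
 \chi^\xi:=\chi_i^{ij}\xi_j,\qquad\ell^\xi(t,x):=\xi x+\chi^\xi(t,x)+\int_0^tc_i^{ij}(s)\xi_j\,ds.
\]
By \eqref{eq:decomp}, $\partial_t\ell^\xi=\dv(a\xi)+\Delta\chi^\xi$ in $Q_1$. Hence
\begin{equation}\label{eq:affine}
 \partial_t\ell^\xi=\dv\big(a\nabla\ell^\xi+(I-a)\nabla\chi^\xi\big)\quad\text{in }Q_1,\qquad\|\chi^\xi\|_\cH\le C\kappa(a)|\xi|.
\end{equation}

The next lemma is the form of \cite[Lemma 2.12]{BCLL} that we need. Here the integrand is just the semigroup, so an integration by parts replaces the sewing lemma. Recall $\cA$ from \eqref{eq:formal}.
\begin{lemma}[Young bound]\label{lem:young}
Let $\alpha\in(0,1)$ and $\beta\in(\frac12,1]$. If $[\nabla\cA_{s,t}]_{C^\alpha(B_2)}\le M(t-s)^\beta$ for $-1\le s\le t\le0$, then $\kappa(a)\le CM$.
\end{lemma}
\begin{proof}
Fix $t$ and $k$, and let $f_s:=\Pi\partial_k\cA_{s,t}$. The map $s\mapsto f_s$ is Lipschitz with values in $H^{-1}$, and $f_t=0$, $\partial_sf_s=-\Pi\partial_ka(s)$. Integrating $\partial_s(P_{t-s}f_s)$ in $H^{-3}$ gives
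\[
 \chi_k(t)=P_{t+1}f_{-1}-\int_{-1}^t\Delta P_{t-s}f_s\,ds.
\]
By \eqref{eq:Pi}, $\|f_s\|_{L^2}\le CM(t-s)^\beta$. For $\tau\le1$, the norms of $P_\tau$ and $\Delta P_\tau$ from $L^2$ to $H^1$ are at most $C\tau^{-1/2}$ and $C\tau^{-3/2}$. Therefore
\[
 \|\chi_k(t)\|_{H^1}\le CM\Big((t+1)^{\beta-\frac12}+\int_{-1}^t(t-s)^{\beta-\frac32}ds\Big)\le CM.\qedhere
\]
\end{proof}

\subsection{Decay of the excess}
\begin{proposition}\label{prop:step}
For every $\mu\in(0,1)$ there are $\theta\in(0,\frac14]$ and $C_*$, depending only on $d,m,K,\mu$, such that every solution of \eqref{eq:F} in $Q_1$ satisfies
\begin{equation}\label{eq:step}
 \cE(\theta)\le\theta^\mu\cE(1)+C_*\big(\kappa(a)D(1)+|F|_{Q_1}\big).
\end{equation}
\end{proposition}
\begin{proof}
Fix $\theta\in(0,\frac14]$ and suppose that no $C_*$ works. We show that $\theta^\mu\le C_0\theta$ for a constant $C_0=C_0(d,m,K)$. This is impossible for small $\theta$.

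\textit{Step 1: normalization.} There are $a_n,F_n,v_n$ that violate \eqref{eq:step} with $C_*=n$. We mark the associated objects by the index $n$. Since $\cE_n(\theta)\le\theta^{-(d+2)/2}\cE_n(1)$, we have $\cE_n(1)>0$, and we may assume $\cE_n(1)=1$. Then
\[
 \cE_n(\theta)>\theta^\mu,\qquad\kappa(a_n)D_n(1)+|F_n|_{Q_1}\to0.
\]
Let $\xi^n:=(\nabla v_n)_{Q_1}$. Since $D_n(1)^2=1+|\xi^n|^2$, both $\kappa(a_n)$ and $\kappa(a_n)|\xi^n|$ tend to zero.

Let $h_n$ be $v_n-\ell_n^{\xi^n}$ minus its mean over $Q_1$. By \eqref{eq:affine},
\begin{equation}\label{eq:hn}
 \partial_th_n=\dv(a_n\nabla h_n+G_n),\qquad G_n:=F_n+(a_n-I)\nabla\chi_n^{\xi^n}\to0\quad\text{in }L^2(Q_1),
\end{equation}
and $|\nabla h_n|_{Q_1}\to1$. By (F2) and (F3), along a subsequence, $h_n\to h$ strongly and $\nabla h_n\to\nabla h$ weakly in $L^2(Q_1)$, with $|h|_{Q_1}+|\nabla h|_{Q_1}\le C$.

We may also assume that $a_n\to\bar a$ and $c_{n,k}\to\bar c_k$ weakly-$*$ in $L^\infty$. The conditions \eqref{eq:ell} are closed and convex, so $\bar a$ satisfies them almost everywhere. Since $\chi_{n,k}\to0$ in $\cH$, \eqref{eq:decomp} gives $\partial_k\bar a=\bar c_k(t)$ in $Q_1$. Thus $\bar a$ is affine in $x$ on $Q_1$, with slope at most $C$.

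\textit{Step 2: convergence of the flux.} Let $\zeta\in C_c^\infty(Q_1)$. Let $f_n$ be one component of $h_n$, and let $f$ be the same component of $h$. By \eqref{eq:hn}, $\partial_t(\zeta f_n)$ is bounded in $L^2((-1,0);H^{-1}(\R^d))$. We apply \eqref{eq:dual} with $\phi=\zeta f_n$ and use the strong convergence of $f_n$:
\[
 \lim_n\int a_n\partial_k(\zeta f_n)=-\lim_n\int c_{n,k}\,\zeta f_n=-\int\bar c_k\,\zeta f=\int\bar a\,\partial_k(\zeta f).
\]
Strong convergence also gives $\int a_nf_n\partial_k\zeta\to\int\bar af\partial_k\zeta$. Subtracting, we obtain $\int\zeta a_n\partial_kf_n\to\int\zeta\bar a\,\partial_kf$. Hence $a_n\nabla h_n\to\bar a\nabla h$ in the sense of distributions, and
\[
 \partial_th=\dv(\bar a\nabla h)\quad\text{in }Q_1.
\]

\textit{Step 3: regularity of the limit.} Since $\bar a$ is affine in $x$, a spatial derivative of $h$ of order $j$ solves \eqref{eq:F} with coefficient $\bar a$ and a source bounded by $C_j|\nabla^jh|$. Using difference quotients and (F1) inductively, we bound all spatial derivatives of $h$ in $L^\infty((-\frac14,0);L^2(B_{1/2}))$. By the Sobolev embedding and the equation,
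\[
 |\nabla h|+|\nabla^2h|+|\partial_th|+|\partial_t\nabla h|\le C\quad\text{on }Q_{1/2}.
\]
So $\xi:=\nabla h(0,0)$ is well defined, $|\xi|\le C$, and $|h-h(0,0)-\xi x|\le C\theta^2$ on $Q_{2\theta}$.

\textit{Step 4: conclusion.} Let $g_n:=h_n-h(0,0)-\ell_n^\xi$. We have $h_n\to h$ and $\chi_n^\xi\to0$ in $L^2(Q_1)$, and the time integral in $\ell_n^\xi$ is at most $C\theta^2$ on $Q_{2\theta}$. Hence $\limsup_n|g_n|_{Q_{2\theta}}\le C\theta^2$. By \eqref{eq:affine} and \eqref{eq:hn}, $g_n$ solves \eqref{eq:F} with coefficient $a_n$ and a source tending to zero in $L^2(Q_1)$. So (F1) gives
\[
 \limsup_n|\nabla g_n|_{Q_\theta}\le C_0\theta.
\]
Finally, $\nabla g_n=\nabla v_n-(\xi^n+\xi)-\nabla\chi_n^{\xi^n+\xi}$, and the last term tends to zero in $L^2$. Thus $\theta^\mu\le\limsup_n\cE_n(\theta)\le C_0\theta$.
\end{proof}

\subsection{A priori estimates}
\begin{theorem}[Growth of the energy]\label{thm:growth}
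Let $\mu$ and $\theta$ be as in Proposition \ref{prop:step}. There is $\Lambda=\Lambda(d,m,K,\mu)>0$ with the following property. Let $v$ solve \eqref{eq:F} in $Q_r(z)$, where $|F|\le\delta(|\nabla v|+L)$ for some constants $\delta,L\ge0$. Then, for all $n\ge0$,
\begin{equation}\label{eq:growth}
 D(z,\theta^nr)\le C\exp\Big(\Lambda\sum_{k<n}\kappa(z,\theta^kr)+\Lambda\delta n\Big)\big(D(z,r)+L\big).
\end{equation}
\end{theorem}
\begin{proof}
Write $D_k,\cE_k,\kappa_k$ for the quantities at $(z,\theta^kr)$, and let $\xi^k$ be the mean of $\nabla v$ over $Q_{\theta^kr}(z)$. Rescaling \eqref{eq:step} gives
\begin{equation}\label{eq:rec}
 \cE_{k+1}\le\theta^\mu\cE_k+C_*(\kappa_k+\delta)(D_k+L).
\end{equation}
Moreover, $|\xi^{k+1}|\le|\xi^k|+\theta^{-(d+2)/2}\cE_k$. Put
\[
 b:=\frac{\theta^{-(d+2)/2}}{1-\theta^\mu}\ge1,\qquad N_k:=|\xi^k|+b\cE_k+L.
\]
Then $D_k+L\le N_k\le(1+b)(D_k+L)$. The two recursions combine to
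\[
 N_{k+1}\le\big(1+bC_*(\kappa_k+\delta)\big)N_k.
\]
This proves \eqref{eq:growth} with $\Lambda=bC_*$.
\end{proof}

\begin{theorem}[Schauder estimate]\label{thm:schauder}
Let $\alpha\in(0,1)$, $\beta\in(\frac12,1]$ and $z_0=(t_0,x_0)$. Suppose that
\[
 [\nabla\cA_{s,t}]_{C^\alpha(B_2(x_0))}\le M(t-s)^\beta\qquad\text{for }t_0-1\le s\le t\le t_0.
\]
Then every solution of \eqref{eq:v} in $Q_1(z_0)$ satisfies
\[
 [v]_{1;Q_{1/2}(z_0)}+[\nabla v]_{\alpha;Q_{1/2}(z_0)}\le C(1+M)^{1+\frac{d+2}{2\alpha}}|\nabla v|_{Q_1(z_0)}.
\]
\end{theorem}
\begin{proof}
Let $z\in\overline{Q_{1/2}(z_0)}$ and $r\le\frac12$. The field $a_{z,r}$ satisfies the hypothesis of Lemma \ref{lem:young} with the constant $Mr^{\alpha+2\beta-1}\le Mr^\alpha$. Hence $\kappa(z,r)\le CMr^\alpha$.

Take $\mu=\frac{1+\alpha}2$ and start the iteration at $r_0:=\frac12(1+M)^{-1/\alpha}$. In the notation of the previous proof, $\kappa_k\le C\theta^{k\alpha}$. So \eqref{eq:growth} with $\delta=L=0$ gives $D_k\le CD_0$. Now \eqref{eq:rec} gives $\cE_{k+1}\le\theta^\mu\cE_k+C\theta^{k\alpha}D_0$, and therefore $\cE_k\le C\theta^{k\alpha}D_0$. Since $D_0\le r_0^{-(d+2)/2}|\nabla v|_{Q_1(z_0)}$, we obtain
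\[
 D(z,r)+r^{-\alpha}\cE(z,r)\le Cr_0^{-\alpha-\frac{d+2}2}|\nabla v|_{Q_1(z_0)}
\]
for $r\le r_0$. The same bound is immediate for $r_0\le r\le\frac12$. The claim follows from (F2) and (F4).
\end{proof}

\section{Corrector estimates along the noise}\label{sec:noise}
In this section $a(t,x)=A(t,x-w_t)$, as in \eqref{eq:frame}.

\subsection{Brownian motion}
Let $w=\sigma W$ with $\sigma>0$, and let $(\cF_t)$ be the filtration of $W$. The constants in this subsection do not depend on $\sigma$. We need Davie's estimate \cite{Dav} for functions with values in a Hilbert space. Its proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:davie}
Let $g$ be a Borel map from $[0,T]\times\R^d$ to a separable Hilbert space, with $\|g\|\le1$. Assume that $g$ is continuously differentiable in the second variable, with bounded derivative. Then, for all $p\ge1$ and $k\le d$,
\[
 \Big(\E\Big\|\int_0^T\partial_kg(s,W_s)\,ds\Big\|^p\Big)^{1/p}\le6\sqrt{pT}.
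\]
\end{lemma}

The next lemma replaces Lemma \ref{lem:young} at the endpoint $\beta=\frac12$.
\begin{lemma}\label{lem:one}
Let $z=(t,x)$ with $t\ge r^2$, and let $J=(s_0,s_1)\subset(-1,0)$. Then $\kappa(\1_Ja_{z,r})$ is $\cF_{t+r^2s_1}$-measurable, and for all $p\ge1$,
\[
 \E\big(\kappa(\1_Ja_{z,r})^p\,\big|\,\cF_{t+r^2s_0}\big)^{1/p}\le C\sigma^{-1}\sqrt{p|J|}.
\]
\end{lemma}
\begin{proof}
Measurability follows from the continuity of $\kappa$. Put $t':=t+r^2s_0$. For $s\in J$ we have $a_{z,r}(s,y)=\tilde A(s,y-\sigma\tilde W_{s-s_0})$, where
\[
 \tilde A(s,y):=A(t+r^2s,\,x-\sigma W_{t'}+ry),\qquad\tilde W_\tau:=r^{-1}(W_{t'+r^2\tau}-W_{t'}).
\]
The field $\tilde A$ is $\cF_{t'}$-measurable, and $\tilde W$ is a Brownian motion independent of $\cF_{t'}$. We may therefore treat $\tilde A$ as deterministic. By mollification in space, the continuity of $\kappa$ and Fatou's lemma, we may also assume that its spatial derivatives of all orders are bounded.

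For $s\in(-1,0)$ and $f\in L^2(\R^d)$, define $T_sf\in\cH$ by
\[
 (T_sf)(\tau):=\1_{\tau>s}P_{\tau-s}f.
\]
Since $\int_0^\infty\|\nabla P_\tau f\|_{L^2}^2d\tau=\frac12\|f\|_{L^2}^2$, we have $\|T_sf\|_\cH^2\le\frac32\|f\|_{L^2}^2$. By \eqref{eq:Pi}, the function
\[
 g(s,y):=T_s\Pi\big(\tilde A(s,\cdot-\sigma y)\big)
\]
therefore satisfies $\|g\|_\cH\le C$, with $C$ independent of the mollification. The corrector of $\1_Ja_{z,r}$ is
\[
 \chi_k=\int_JT_s\Pi\big((\partial_k\tilde A)(s,\cdot-\sigma\tilde W_{s-s_0})\big)ds=-\frac1\sigma\int_J\partial_{y_k}g(s,\tilde W_{s-s_0})\,ds.
\]
Lemma \ref{lem:davie} gives the claim.
\end{proof}

\begin{proposition}[Sum over scales]\label{prop:sum}
Let $\theta\in(0,\frac12]$ and $\Lambda>0$. There is $C_1=C_1(d,m,K,\Lambda)$ such that, for all $z=(t,x)$ and $r>0$ with $t\ge r^2$, and all $n\ge0$,
\[
 \E\exp\Big(\Lambda\sigma\sum_{k<n}\kappa(z,\theta^kr)\Big)\le e^{C_1(n+2)}.
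\]
\end{proposition}
\begin{proof}
Let $t_j:=t-\theta^{2j}r^2$. For $j\ge k$ put
\[
 J_{k,j}:=\big(-\theta^{2(j-k)},-\theta^{2(j+1-k)}\big),\qquad\kappa_{k,j}:=\kappa\big(\1_{J_{k,j}}a_{z,\theta^kr}\big).
\]
In the original time variable, $J_{k,j}$ corresponds to $(t_j,t_{j+1})$. Since $\kappa$ is a continuous seminorm, $\kappa(z,\theta^kr)\le\sum_{j\ge k}\kappa_{k,j}$. Thus
\[
 \sigma\sum_{k<n}\kappa(z,\theta^kr)\le\sum_{j\ge0}Y_j,\qquad Y_j:=\sigma\sum_{0\le k\le\min\{j,n-1\}}\kappa_{k,j}.
\]
Let $b_j:=\theta^{\max\{j-n,0\}}\le1$. By Lemma \ref{lem:one} and Minkowski's inequality, $Y_j$ is $\cF_{t_{j+1}}$-measurable and $\E(Y_j^p|\cF_{t_j})^{1/p}\le Cb_j\sqrt p$. Hence
\[
 \E\big(e^{\Lambda Y_j}\,\big|\,\cF_{t_j}\big)\le1+b_j\sum_{p\ge1}\frac{(C\Lambda)^pp^{p/2}}{p!}\le e^{C_1b_j}.
\]
Since $\sum_jb_j\le n+2$, successive conditioning and monotone convergence complete the proof.
\end{proof}

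\subsection{Fractional Brownian motion}
\begin{lemma}\label{lem:avg}
Let $w=\sigma W^H$ with $H<\frac12$ and $\sigma>0$, and let $0<\alpha<\min\{1,\frac1{2H}-1\}$. There is $\beta\in(\frac12,1)$ with the following property. For every $T>0$ and every ball $B$ there is a random variable $M$, with moments of all orders, such that almost surely
\[
 [\nabla\cA_{s,t}]_{C^\alpha(B)}\le M(t-s)^\beta\qquad\text{for all }0\le s\le t\le T.
\]
\end{lemma}
\begin{proof}
Here constants may also depend on $\sigma,T,B$. Choose $\alpha_1\in(\alpha,1)$ with $\beta_1:=1-H(1+\alpha_1)>\frac12$, and let $\beta\in(\frac12,\beta_1)$. We use the representation
\[
 W^H_\tau=c_H\int_{-\infty}^\tau\big((\tau-r)^{H-\frac12}-(-r)_+^{H-\frac12}\big)dW_r,
\]
where $W$ is a two-sided Brownian motion whose increments generate $(\cF_r)$. For $0\le r<\tau$, the conditional law of $w_\tau$ given $\cF_r$ is Gaussian with covariance $c\sigma^2(\tau-r)^{2H}I$, where $c=c(H)>0$.

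Assume first that all spatial derivatives of $A$ are bounded. Fix an entry $f$ of $A$, an index $k$ and points $x,y$. Put
\[
 G(\tau,\cdot):=(\partial_kf)(\tau,x-\cdot)-(\partial_kf)(\tau,y-\cdot),\qquad Z:=\int_s^tG(\tau,w_\tau)\,d\tau.
\]
Moving the derivatives and the difference onto the Gaussian density gives
\[
 \big|\E(\nabla^jG(\tau,w_\tau)\,|\,\cF_r)\big|\le C|x-y|^{\alpha_1}(\tau-r)^{-H(1+j+\alpha_1)},\qquad j=0,1,
\]
where $C$ depends on $A$ only through $K$. The Clark--Ocone formula reads
\[
 Z=\E(Z|\cF_s)+c_H\sigma\int_s^t\Big(\int_r^t(\tau-r)^{H-\frac12}\,\E(\nabla G(\tau,w_\tau)\,|\,\cF_r)\,d\tau\Big)\cdot dW_r.
\]
The first term is at most $C|x-y|^{\alpha_1}(t-s)^{\beta_1}$. The inner integrand is at most $C|x-y|^{\alpha_1}(\tau-r)^{\beta_1-3/2}$, which is integrable in $\tau$. By the Burkholder--Davis--Gundy inequality, for every $p\ge2$,
\[
 \|\nabla\cA_{s,t}(x)-\nabla\cA_{s,t}(y)\|_{L^p(\Omega)}\le C_p|x-y|^{\alpha_1}(t-s)^{\beta_1}.
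\]
We apply Kolmogorov's criterion in space for fixed $s,t$, and then in time to $t\mapsto\nabla\cA_{0,t}$ with the seminorm $[\,\cdot\,]_{C^\alpha(B)}$. This proves the claim, with moment bounds that depend on $A$ only through $K$.

For general $A$, let $M_n$ be the random variables obtained for a sequence of spatial mollifications. H\"older seminorms are lower semicontinuous under convergence of distributions. So the bound holds with $M:=\liminf_nM_n$, and Fatou's lemma controls the moments of $M$.
\end{proof}

\section{Regularity and singularities under transport noise}\label{sec:final}
\subsection{H\"older continuity}
\begin{theorem}\label{thm:BM}
There are $\sigma_0\ge2$ and $C$, depending only on $d,m,K$, with the following property. Let $w=\sigma W$ with $\sigma>\sigma_0$, and put $\alpha':=1-\frac{\sigma_0}{2\sigma}$. For every cylinder $Q_R(z_0)\subset(0,\infty)\times\R^d$ there is a random variable $\Xi$ with $(\E\,\Xi^\sigma)^{1/\sigma}\le C$ such that, almost surely, every solution of \eqref{eq:v} in $Q_R(z_0)$ satisfies
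\[
 [v]_{\alpha';Q_{R/2}(z_0)}\le\Xi\,R^{1-\alpha'}|\nabla v|_{Q_R(z_0)}.
\]
\end{theorem}
\begin{proof}
Parabolic scaling preserves \eqref{eq:ell} and the law of $\sigma W$, so we may take $R=1$. Let $\theta,\Lambda$ be the constants of Theorem \ref{thm:growth} for $\mu=\frac12$, and let $C_1$ be given by Proposition \ref{prop:sum}. Choose $\sigma_0\ge2$ such that
\[
 \theta^{\frac{\sigma_0}2-(d+2)}e^{C_1}\le\tfrac12.
\]
Put $r_n:=\theta^n/2$ and $Q':=\overline{Q_{1/2}(z_0)}$. Choose deterministic grids $\Gamma_n\subset Q'$, with at most $C\theta^{-n(d+2)}$ points, such that each $z\in Q'$ satisfies $Q_{r_n/2}(z)\subset Q_{r_n}(z')$ for some $z'\in\Gamma_n$. Define
\[
 \Xi_0:=\sup_{n\ge0}\ \max_{z'\in\Gamma_n}\ \theta^{\frac{n\sigma_0}{2\sigma}}\exp\Big(\Lambda\sum_{k<n}\kappa(z',r_k)\Big).
\]
By Proposition \ref{prop:sum},
\[
 \E\,\Xi_0^\sigma\le C\sum_{n\ge0}\theta^{-n(d+2)}\theta^{n\sigma_0/2}e^{C_1(n+2)}\le C.
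\]

Let $z\in Q'$ and $r\le\frac14$. Choose $n$ with $r_{n+1}<2r\le r_n$, and $z'\in\Gamma_n$ as above. Then $D(z,r)\le CD(z',r_n)$ and $\theta^{-n}\le r^{-1}$. Theorem \ref{thm:growth} with $\delta=L=0$, applied in $Q_{1/2}(z')\subset Q_1(z_0)$, gives
\begin{equation}\label{eq:morrey}
 D(z,r)\le C\,\Xi_0\,r^{-\frac{\sigma_0}{2\sigma}}|\nabla v|_{Q_1(z_0)}.
\end{equation}
Since $\alpha'\ge\frac12$, (F2) and (F4) give the claim with $\Xi=C\Xi_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Almost surely, Theorem \ref{thm:BM} holds with finite $\Xi$ for all cylinders with rational centre and radius. Each point of the domain of $v$ lies in $Q_{R/2}(z_0)$ for one such cylinder $Q_R(z_0)$ that is compactly contained in this domain. Hence $v\in C_{\rm loc}^{\alpha'/2,\alpha'}$. Since $\alpha<\alpha'$, the path $w$ is almost surely locally H\"older of order $\alpha/(2\alpha')$. So $u(t,x)=v(t,x+w_t)$ belongs to $C_{\rm loc}^{\alpha/2,\alpha}$.
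\end{proof}

\begin{corollary}\label{cor:quasi}
There is $\delta_0=\delta_0(d,m,K)>0$ such that the following holds almost surely when $\sigma>\sigma_0$. Let $u$ be a weak solution, defined through \eqref{eq:frame}, of
\[
 du=\dv(A\nabla u+F)\,dt+\sigma\partial_ku\circ dW_t^k,
\]
where $F$ is measurable and $|F|\le\delta_0(|\nabla u|+L)$ for some $L<\infty$. Then $u$ is locally H\"older continuous. In particular, $F$ may depend on $u$, $\nabla u$ and $W$.
\end{corollary}
\begin{proof}
Choose $\delta_0$ with $e^{\Lambda\delta_0}=\theta^{-1/4}$, and use Theorem \ref{thm:growth} with $\delta=\delta_0$. Then \eqref{eq:morrey} is replaced by $D(z,r)\le C\Xi_0r^{-3/4}(|\nabla v|_{Q_1(z_0)}+L)$. We conclude by (F2) and (F4) as before.
\end{proof}

\subsection{Gradient estimates}
\begin{theorem}\label{thm:fBm}
Let $w=\sigma W^H$ with $H<\frac12$ and $\sigma>0$, and let $0<\alpha<\min\{1,\frac1{2H}-1\}$. For every cylinder $Q_R(z_0)\subset(0,\infty)\times\R^d$ there is a random variable $\Xi$, with moments of all orders, such that almost surely every solution of \eqref{eq:v} in $Q_R(z_0)$ satisfies
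\begin{equation}\label{eq:grad}
 [v]_{1;Q_{R/2}(z_0)}+[\nabla v]_{\alpha;Q_{R/2}(z_0)}\le\Xi\,|\nabla v|_{Q_R(z_0)}.
\end{equation}
\end{theorem}
\begin{proof}
Parabolic scaling reduces the claim to $R=1$, with $\sigma$ replaced by $\sigma R^{2H-1}$. Now combine Lemma \ref{lem:avg} with Theorem \ref{thm:schauder}.
\end{proof}
Theorem \ref{thm:main} (ii) follows by taking rational cylinders and rational $\alpha$, since $\nabla u(t,x)=\nabla v(t,x+w_t)$.

\begin{remark}[Optimality of the exponent]
For $\frac14<H\le\frac12$ and $\alpha>\frac1{2H}-1$, the estimate \eqref{eq:grad} cannot hold in general with square integrable $\Xi$. Take $d=1$, $m=2$ and
\[
 A(x)(\xi^1,\xi^2)=(\xi^1,\xi^2+f(x)\xi^1),\qquad f(x)=\frac12\sum_{j\ge1}j^{-2}\cos(2^jx).
\]
Let $v^1=x$, and let $v^2$ be the periodic solution of $\partial_tv^2=\partial_x^2v^2+\partial_xf(x-w_t)$ with $v^2(0)=0$. The energy estimate bounds $|\nabla v|_{Q_R(z_0)}$ by a deterministic constant. For $t\ge1$ and $N=2^j$, the $N$-th Fourier coefficient $q_N$ of $\partial_xv^2(t)$ satisfies
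\begin{align*}
 \E|q_N|^2&=\frac{N^4}{16j^4}\int_0^t\!\!\int_0^te^{-N^2(2t-s-s')}e^{-\frac12\sigma^2N^2|s-s'|^{2H}}ds\,ds'\\
 &\ge c(\sigma)\,j^{-4}N^{2-\frac1H}.
\end{align*}
For the lower bound we restrict to $t-s\le N^{-2}$ and $0\le s-s'\le N^{-1/H}$. Since $N^\alpha|q_N|\le C[\partial_xv^2(t)]_{C^\alpha(\R)}$, this seminorm has infinite second moment.
\end{remark}

\subsection{Persistence of singularities}
Let $d=m\ge3$. De Giorgi's system \cite{DG} is given by
\begin{equation}\label{eq:DG}
 A(x)\xi=\xi+\big(V(x)\cdot\xi\big)V(x),\qquad V(x)=(d-2)I+d\,\frac{x\otimes x}{|x|^2},
\end{equation}
with $A(0)=I$. It has the stationary weak solution
\[
 U(x)=\frac x{|x|^\gamma},\qquad\gamma=\frac d2\Big(1-\frac1{\sqrt{(2d-2)^2+1}}\Big)\in\Big(1,\frac d2\Big).
\]
The field $A$ satisfies \eqref{eq:ell} with $K=K(d)$ and is homogeneous of degree zero. Moreover, $|A(x-y)-A(x)|\le C|y|/|x|$.

\begin{theorem}\label{thm:sing}
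Let $A$ be given by \eqref{eq:DG}. There are $\varepsilon>0$ and $u_0\in C_c^\infty(\R^d;\R^d)$ with the following properties.
\begin{enumerate}[(i)]
 \item Suppose that $\limsup_{t\uparrow t_0}|w_t-w_{t_0}|/\sqrt{t_0-t}<\varepsilon$ for some $t_0>0$. Then \eqref{eq:main} has a weak solution, starting from smooth compactly supported data at an earlier time, that is unbounded in every neighbourhood of $(t_0,0)$.
 \item Let $w=\sigma W$. With probability tending to one as $\sigma\to0$, the energy solution of \eqref{eq:main} with $u(0)=u_0$ is not locally bounded in $(0,\infty)\times\R^d$.
\end{enumerate}
\end{theorem}

We work in $X:=L^2(\R^d,(1+|x|^2)^{-(d+1)/2}dx)$, which contains $U$, $\nabla U$ and all bounded functions. The logarithm of the weight has bounded gradient. Hence, by the variational theory \cite{Lio}, the Cauchy problem for \eqref{eq:F} on $\R^d$ has a unique solution with $v\in C_tX$ and $\nabla v\in L^2_tX$. For $t-s\le1$ it satisfies
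\begin{equation}\label{eq:energy}
 \|v(t)\|_X^2+\int_s^t\|\nabla v\|_X^2\,d\tau\le C\Big(\|v(s)\|_X^2+\int_s^t\|F\|_X^2\,d\tau\Big).
\end{equation}
The same holds with $L^2(\R^d)$ in place of $X$.

Consider the solutions with coefficient $A$, without source, whose data at time $-1$ lie in a bounded subset of $X$. By (F3), and by (F1) applied to differences of solutions, for $-1<s<t\le0$ they form a relatively compact subset of
\begin{equation}\label{eq:compact}
 C([s,t];L^2(B_1))\cap L^2((s,t);H^1(B_1)).
\end{equation}

Let $J:=[-1,-\frac14]$. For a continuous path $y:J\to\R^d$, define $S_y:X\to X$ by
\[
 S_y\phi:=v(-\tfrac14,\cdot/2),\qquad\text{where}\quad\partial_tv=\dv\big(A(x-y_t)\nabla v\big),\quad v(-1)=\phi.
\]

\begin{lemma}\label{lem:cont}
$\|S_y-S_0\|_{X\to X}\to0$ as $\|y\|_\infty\to0$.
\end{lemma}
\begin{proof}
Let $\|\phi_n\|_X\le1$ and $\varrho_n:=\|y^n\|_\infty^{1/2}\to0$. Let $v_n$ and $h_n$ be the solutions with datum $\phi_n$ for the coefficients $a_n(t,x):=A(x-y^n_t)$ and $A$, respectively. Then $v_n-h_n=e_n+e_n'$, where $e_n$ and $e_n'$ solve \eqref{eq:F} with coefficient $a_n$, zero initial data, and sources
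\[
 F_n:=\1_{|x|\le\varrho_n}(a_n-A)\nabla h_n,\qquad F_n':=\1_{|x|>\varrho_n}(a_n-A)\nabla h_n.
\]
Since $|F_n'|\le C\varrho_n|\nabla h_n|$, \eqref{eq:energy} gives $e_n'(-\frac14)\to0$ in $X$.

The sequence $F_n$ is bounded in $L^2(J\times\R^d)$, and it tends to zero weakly because its supports shrink. By the compactness in \eqref{eq:compact}, it tends to zero strongly on $(-\frac34,-\frac14)\times\R^d$.

The functions $e_n$ are bounded in the unweighted spaces $L^\infty_tL^2$, $L^2_tH^1$ and $H^1_tH^{-1}$. Since $a_n\to A$ boundedly and almost everywhere, every weak limit solves the system with coefficient $A$, zero source and zero datum. So every weak limit vanishes. By (F3) and the decay of the weight, $e_n\to0$ in $L^2(J;X)$. Choose $s_n\in[-\frac34,-\frac12]$ with $\|e_n(s_n)\|_X\to0$. Then \eqref{eq:energy} on $[s_n,-\frac14]$ gives $e_n(-\frac14)\to0$ in $X$. Since dilation is bounded on $X$, we obtain $(S_{y^n}-S_0)\phi_n\to0$.
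\end{proof}

\begin{lemma}\label{lem:cone}
There are $\varepsilon>0$, $\lambda>1$, an equivalent norm $\|\cdot\|_*$ on $X$ and a cone $\cC\subset X$ with nonempty interior such that
\[
 S_y\phi\in\cC\quad\text{and}\quad\|S_y\phi\|_*\ge\lambda\|\phi\|_*\qquad\text{whenever }\phi\in\cC,\ \|y\|_\infty\le\varepsilon.
\]
\end{lemma}
\begin{proof}
By homogeneity, $S_0^n\phi=h(-4^{-n},2^{-n}\cdot)$, where $h$ is the solution with coefficient $A$ and $h(-1)=\phi$. For $f\in X$ and $\varrho>0$, a change of variables gives
\begin{equation}\label{eq:tail}
 \big\|(\1_{|x|\ge\varrho}f)(2^{-n}\cdot)\big\|_X\le C_\varrho2^{-n/2}\|f\|_X.
\end{equation}
By \eqref{eq:compact} and \eqref{eq:tail} with $\varrho=1$, for $n\ge1$ the operator $S_0^n$ is the sum of a compact operator and an operator of norm at most $C2^{-n/2}$. So the essential spectral radius of $S_0$ is at most $2^{-1/2}$. In particular, the spectrum of its complexification has only finitely many points outside the unit disc. One of them is $2^{\gamma-1}$, because $S_0U=2^{\gamma-1}U$.

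Choose $\lambda\in(1,2^{\gamma-1})$ such that the circle of radius $\lambda$ does not meet the spectrum. Let $\pi_+$ and $\pi_-$ be the spectral projections for the exterior and the interior of this circle. They are real operators, and $\pi_+U=U$. By the spectral radius formula, there are $\lambda_-<\lambda<\lambda_+$ and an equivalent norm with $\|\phi\|_*=\max\{\|\pi_+\phi\|_*,\|\pi_-\phi\|_*\}$ such that
\[
 \|S_0\pi_+\phi\|_*\ge\lambda_+\|\pi_+\phi\|_*,\qquad\|S_0\pi_-\phi\|_*\le\lambda_-\|\pi_-\phi\|_*.
\]
Let $\cC:=\{\phi:\|\pi_-\phi\|_*\le\|\pi_+\phi\|_*\}$. Its interior contains $U$. By Lemma \ref{lem:cont}, we can choose $\varepsilon$ such that $\|S_y-S_0\|_*\le\min\{\lambda_+-\lambda,\lambda-\lambda_-\}$ for $\|y\|_\infty\le\varepsilon$. Then, for $\phi\in\cC$,
\[
 \|\pi_+S_y\phi\|_*\ge\lambda\|\phi\|_*\ge\|\pi_-S_y\phi\|_*.\qedhere
\]
\end{proof}

We use the existence of Brownian slow points \cite{Davis}, in the following form obtained by time reversal. Almost surely, every open interval of positive times contains a point $t_0$ with
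\begin{equation}\label{eq:slow}
 \limsup_{t\uparrow t_0}\frac{|W_t-W_{t_0}|}{\sqrt{t_0-t}}<2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Choose a nonzero $u_0\in C_c^\infty$ in the interior of $\cC$. After decreasing $\varepsilon$, we have $u_0(r(\cdot-x'))\in\cC$ whenever $|r-1|\le\varepsilon$ and $|x'|\le\varepsilon$.

Suppose that $0<r^2\le t_0$ and
\begin{equation}\label{eq:calm}
 |w_t-w_{t_0}|\le\varepsilon\sqrt{t_0-t}\qquad\text{for }t_0-r^2\le t\le t_0.
\end{equation}
Let $u$ be an energy solution on $[t_0-r^2,\infty)\times\R^d$. Put
\[
 y_s:=r^{-1}(w_{t_0+r^2s}-w_{t_0}),\qquad\tilde v(s,x):=u\big(t_0+r^2s,\,r(x-y_s)\big).
\]
Then $\partial_s\tilde v=\dv(A(x-y_s)\nabla\tilde v)$. The functions $\phi_n:=\tilde v(-4^{-n},2^{-n}\cdot)$ satisfy $\phi_{n+1}=S_{y^n}\phi_n$, where $y^n_s:=2^ny_{4^{-n}s}$. By \eqref{eq:calm}, $|y^n|\le\varepsilon$ on $J$. Hence, if $\phi_0\in\cC\setminus\{0\}$, Lemma \ref{lem:cone} gives $\|\phi_n\|_*\ge\lambda^n\|\phi_0\|_*\to\infty$.

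If $\tilde v$ were essentially bounded on some $Q_\varrho$, then the same bound would hold on every time slice of $Q_\varrho$, by continuity in $L^2$. Together with \eqref{eq:energy} and \eqref{eq:tail}, this would bound $\|\phi_n\|_X$. So $u$ is unbounded in every neighbourhood of $(t_0,0)$ whenever $\phi_0\in\cC\setminus\{0\}$.

For (i), choose $r$ so small that \eqref{eq:calm} holds, and choose the initial datum such that $\phi_0=u_0$.

For (ii), consider
\[
 \Theta:=\inf_{t_0\in[1,1+\varepsilon]}\ \sup_{0\le t<t_0}\frac{|W_t-W_{t_0}|}{\sqrt{t_0-t}}.
\]
This is a lower semicontinuous function of the path, and it is almost surely finite by \eqref{eq:slow}. On the event $\{\sigma\Theta<\varepsilon\}$, \eqref{eq:calm} holds with $r=\sqrt{t_0}$ for some $t_0\in[1,1+\varepsilon]$. Moreover, $\phi_0=u_0(r(\cdot-y_{-1}))\in\cC\setminus\{0\}$. The probability of this event tends to one as $\sigma\to0$.
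\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
If $w\in C^\beta_{\rm loc}$ with $\beta>\frac12$, then Theorem \ref{thm:sing} (i) applies at every $t_0>0$. If $w=\sigma W$ with $\sigma<\sigma_1:=\varepsilon/2$, it applies at every time satisfying \eqref{eq:slow}.
\end{proof}

\appendix
\section{Auxiliary proofs}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:davie}]
We follow \cite{FPS,Sha} and check that the constant does not depend on the target space. By scaling, let $T=1$. Orthogonal projections reduce the claim to a finite-dimensional target. Next, extend $g$ by zero in time and mollify it in $(s,y)$. The bound $\|g\|\le1$ is preserved, and the derivatives $\partial_kg$ converge boundedly and almost everywhere. Since $W_s$ has a density, we may therefore assume that $g$ is smooth with bounded derivatives.

Let $Z_s:=g(s,W_s)$. By It\^o's formula, $\int_0^1\partial_kg(s,W_s)ds$ is the covariation $[Z,W^k]_1$. This is the limit of the right-point Riemann sums of $Z\,dW^k$ minus the left-point sums. The reversed process $\hat W_s:=W_{1-s}$ is a semimartingale in its own filtration, with
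\[
 d\hat W_s=dW'_s-\frac{\hat W_s}{1-s}\,ds
\]
for a Brownian motion $W'$. The right-point sums converge to $-\int_0^1Z_{1-s}\,d\hat W_s^k$. Hence
\[
 \int_0^1\partial_kg(s,W_s)\,ds=-\int_0^1Z_s\,dW^k_s-\int_0^1Z_{1-s}\,dW'^k_s+\int_0^1Z_s\frac{W_s^k}s\,ds.
\]

Let $p\ge2$, and let $M_t$ be either stochastic integral up to time $t$. Since $\|Z\|\le1$, It\^o's formula gives
\[
 \frac d{dt}\E\|M_t\|^p\le\frac{p(p-1)}2\big(\E\|M_t\|^p\big)^{1-\frac2p},
\]
so $(\E\|M_1\|^p)^{1/p}\le\sqrt p$. By Minkowski's inequality, the last term has $L^p$-norm at most $\int_0^1s^{-1}\|W^k_s\|_{L^p(\Omega)}ds\le2\sqrt p$. The total is at most $4\sqrt p$. For $1\le p<2$ we use the case $p=2$ and $4\sqrt2<6$.
\end{proof}

\end{document}
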